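\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newtheorem{Thm}{Theorem}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}

\title{On the eigenvalue distribution of non-Hermitian random matrices with local interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider matrices $A+X$ acting on a tensor product of $L$ spaces of dimension $q$. Here $A$ is a finite section of an arbitrary bounded operator, and $X$ is a sum of independent Gaussian two-site interactions over the edges of a connected graph. We prove that if the mixed moments of $A$ and $X$ converge as $q\to\infty$, then the eigenvalue distribution converges almost surely to the Brown measure of the limit. This justifies the method of Hermitization for open many-body systems with random local interactions. It also shows that noise with $O(q^4)$ parameters is enough to regularize non-normal matrices of size $q^L$.
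\end{abstract}

\section{Introduction}\label{sec1}

Spectral determinants give the most direct access to the eigenvalues of non-Hermitian random matrices. If $W$ has size $D\times D$, its normalized eigenvalue counting measure is
\[
\mu_W=\frac{1}{2\pi D}\,\Delta_z\ln|\det(zI-W)| .
\]
Fyodorov and Khoruzhenko \cite{FK} were motivated by the two standard models of an open chaotic system, $W=AU$ with $U$ Haar unitary and $W=H+i\Gamma$ with $H$ a random Hamiltonian. They computed the integer moments of $|\det(zI-AU)|^2$ and asked for which ensembles
\begin{equation}\label{ber}
\lim_{D\to\infty}\frac1D\left\langle\ln|\det(zI-W)|^2\right\rangle
=\lim_{D\to\infty}\frac1D\ln\left\langle|\det(zI-W)|^2\right\rangle .
\end{equation}
Here and below angle brackets denote expectation. For invariant ensembles they found that the right-hand side agrees with the method of Hermitization and with the Brown measure computed in \cite{HL}. They also pointed out that Hermitization involves a regularization which requires proof.

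The regularization consists in replacing $|\det M|$ by
\begin{equation}\label{deteta}
{\det}_\eta M=\prod_i\max(\sigma_i(M),\eta),\qquad \eta>0,
\end{equation}
where $\sigma_1(M)\ge\sigma_2(M)\ge\dots$ are the singular values. If one lets $D\to\infty$ first and $\eta\to0$ afterwards, the answer depends only on the limiting moments of $W$ and $W^*$. It is the Brown measure \cite{Br}. The eigenvalues correspond to the opposite order of limits, and a single Jordan block shows that the two orders can give different answers.

The limits have since been interchanged in many ensembles. These include the matrices $AU$ \cite{GKZ,RV} and matrices with independent entries \cite{TV}. Han and Song \cite{HS} recently treated general variance profiles by proving a version of (\ref{ber}). Polynomials in Ginibre matrices were treated in \cite{CGH,Han}, and arbitrary polynomials in GUE matrices in \cite{CKMYZ}. For a general deterministic matrix the basic result is due to \'Sniady \cite{Sn}, who showed that a small Ginibre perturbation makes the eigenvalues follow the Brown measure. Polynomially small noise is studied in \cite{GWZ,BPZ}, and sparse noise in \cite{SSZ}. In all these models the number of independent random parameters is at least of the order of $D$.

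A many-body Hamiltonian is of a different kind. It is a sum of terms each of which acts on two subsystems only. The corresponding random matrix model \cite{ML} has $L$ sites of dimension $q$, with a GUE matrix on each edge of a graph. Its size is $D=q^L$, while it has only $O(D^{4/L})$ parameters. Its limiting moments as $q\to\infty$ are known \cite{CC}, and so are its limiting norms \cite{CY,CGH2}. We are not aware of any result on the complex eigenvalues that appear when a general loss term, or another non-Hermitian matrix, is added to it.

Our main result, Theorem \ref{thm1}, states that these eigenvalues follow the Brown measure. The graph may be any connected graph. The added matrix may be a finite section of any bounded operator, however far from normal, provided the moments that define the Brown measure converge. The result is deduced from a finite-size inequality, Theorem \ref{thm2}, which holds for every matrix. The same inequality gives a version of \'Sniady's theorem for two-site noise, Theorem \ref{thm3}. We shall also see that (\ref{ber}) is false in these ensembles when $L\ge5$, so the second moment of the determinant cannot be used.

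\section{Statement of main results and discussion}\label{sec2}

Fix a connected graph with vertices $1,\dots,L$, where $L\ge2$. The vertices will be called sites. Multiple edges are allowed, and loops are not. For each edge $e$ fix a complex number $c_e\ne0$. Put $\cH_q=(\C^q)^{\otimes L}$ and
\begin{equation}\label{X}
X_q=\sum_e c_eH_e .
\end{equation}
The $H_e$ are independent GUE matrices of size $q^2$, and $H_e$ acts on the two sites of $e$ and as the identity on the other sites. A GUE matrix of size $N$ is always normalized by $\langle|H_{ij}|^2\rangle=1/N$. For real $c_e$ the matrix $X_q$ is the random local Hamiltonian of \cite{ML}. If every edge is doubled, with coefficients $1/\sqrt2$ and $i/\sqrt2$, we speak of \emph{Ginibre couplings}.

For $p<q$ we regard $\C^p$ as a subspace of $\C^q$, so that $\cH_p\subset\cH_q\subset\ell^2(\N^L)$. If $A$ is a bounded operator on $\ell^2(\N^L)$, its \emph{finite section} $A_q$ is its compression to $\cH_q$.

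Let $w$ belong to a von Neumann algebra with a faithful normal tracial state $\tau$. The function $z\mapsto\tau(\ln|z-w|)$ is subharmonic, and the Brown measure of $w$ is the probability measure $\mu_w=\frac1{2\pi}\Delta_z\tau(\ln|z-w|)$, see \cite{Br}.

\begin{Thm}\label{thm1}
Let $A$ be a bounded operator on $\ell^2(\N^L)$ and let $W_q=A_q+X_q$. Suppose that there are elements $a,x$ of a tracial von Neumann algebra such that
\begin{equation}\label{mom}
\lim_{q\to\infty}q^{-L}\left\langle\tr P(A_q,A_q^*,X_q,X_q^*)\right\rangle=\tau\left(P(a,a^*,x,x^*)\right)
\end{equation}
for every non-commutative polynomial $P$. Then for every $z\in\C$, almost surely,
\begin{equation}\label{pot}
\lim_{q\to\infty}q^{-L}\ln|\det(zI-W_q)|=\tau(\ln|z-a-x|)>-\infty .
\end{equation}
Moreover, $\mu_{W_q}$ converges weakly to $\mu_{a+x}$ almost surely.
\end{Thm}

\emph{Remark.} Condition (\ref{mom}) contains no information on small singular values, and it is easy to check in examples. Suppose that $A$ is a finite sum of tensor products of one-site operators whose finite sections converge jointly in $*$-moments. Each term in the Wick expansion of (\ref{mom}) then factorizes over the sites. Each factor is a term of the usual genus expansion for GUE matrices of size $q$, so it converges. Condition (\ref{mom}) also passes to norm limits of such $A$. Two examples are:
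\begin{itemize}
\item Toeplitz operators $A_{kl}=\hat f(k-l)$, $k,l\in\N^L$, with a continuous symbol $f$ on the $L$-dimensional torus;
\item diagonal operators $A_{kk}=V(\xi_{k_1},\dots,\xi_{k_L})$, where $V$ is a continuous complex function and $(\xi_k)$ is a bounded real sequence with a limiting empirical distribution.
\end{itemize}
With real $c_e$ and imaginary $V$, the second example gives the density of resonances of $H+i\Gamma$ for a local Hamiltonian $H$.

\medskip

The next theorem is the estimate behind Theorem \ref{thm1}. It bounds the true determinant from below by the regularized determinant of a slightly smaller corner. The regularization parameter depends on the ratio of the two sizes, but not on the sizes themselves.

\begin{Thm}\label{thm2}
Let $R\ge1$. There are positive constants $C,c,\delta_0,q_0$, depending only on $R$, the graph and the $c_e$, with the following property. Let $q\ge q_0$, $0<t\le1$, and let $p$ be an integer with $0<\delta:=1-p/q\le\delta_0$. Let $B$ be any matrix on $\cH_q$ with $\|B\|\le R$. Put $W=B+tX_q$, and let $W'$ be the compression of $W$ to $\cH_p$. Then with probability at least $1-Ce^{-cq}$,
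\begin{equation}\label{main}
\ln|\det W|\ \ge\ \ln{\det}_\eta W'-Cq^L\,\delta\ln\frac1{\delta t},
\qquad\text{where}\quad\eta=(t/2)^{C\delta^{-2L}} .
\end{equation}
\end{Thm}

The explicit dependence on $t$ allows the noise to vanish in the limit.

\begin{Thm}\label{thm3}
Let $X_q$ have Ginibre couplings, and let $A$ be a bounded operator on $\ell^2(\N^L)$ whose finite sections converge in $*$-moments to $a$.

(i) There is a sequence $t_q\to0$ such that $\mu_{A_q+t_qX_q}\to\mu_a$ weakly in probability.

(ii) Let $A$ be a Toeplitz operator whose symbol $f$ is a trigonometric polynomial. Then every positive sequence $t_q\to0$ with $\ln(1/t_q)\le q^{1/(5L)}$ has this property, and $\mu_a$ is the distribution of $f$ on the torus.
\end{Thm}

Let us return to (\ref{ber}). The normalized trace of one of the matrices $H_e$ equals $g/q^2$, where $g$ is a standard normal variable independent of the traceless part. Thus $\det(zI-W_q)$ is a polynomial in $g$ of degree $D=q^L$ with leading coefficient $(-c_e/q^2)^D$. Keeping only its component along the Hermite polynomial of degree $D$, we get $\langle|\det(zI-W_q)|^2\rangle\ge|c_e/q^2|^{2D}D!$. Hence
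\[
\frac1D\ln\left\langle|\det(zI-W_q)|^2\right\rangle\ge(L-4)\ln q-O(1).
\]
For $L\ge5$ the right-hand side of (\ref{ber}) is therefore infinite, although the Hermitization prediction is correct.

The proof of Theorem \ref{thm2} has three steps. In Section \ref{sec3} we show that the determinant at a typical value of the noise is not much smaller than at any value obtained by changing the entries outside the corner. It then suffices to find one good choice of those entries. In Section \ref{sec4} we lift the small singular values of $W'$ by adding certain products of two-site operators. Such products do not occur in (\ref{X}). In Section \ref{sec5} we obtain them exactly, as a Schur complement of a sum of two-site operators, using the $q-p$ spare levels at each site. Theorems \ref{thm1} and \ref{thm3} are proved in Section \ref{sec6}.

Several ideas are borrowed. Sj\"ostrand \cite{Sj}, in his work on random potentials, lifts a fixed fraction of the small singular values at a time and then passes from one good perturbation to typical ones by complex analysis. We follow this general plan. Lemma \ref{squeeze} uses the entropy form of the Loomis--Whitney inequality \cite{LW}. Lemma \ref{mix} adapts a standard argument from the theory of unitary designs \cite{HaL,HM}. The construction in Section \ref{sec5} is a non-Hermitian version of Feynman's clock \cite{Fe} and of the perturbation gadgets of \cite{KKR}.

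Some questions remain open. Theorem \ref{thm2} holds for every $B$, but in Theorems \ref{thm1} and \ref{thm3} we need the corners of $A_q$ to have the same limit as $A_q$. This is why we use finite sections. We do not know whether these theorems hold for an arbitrary bounded sequence of unrelated matrices $A_q$. We also do not know whether connectedness is necessary, and we do not treat the multiplicative model in which $U$ is a local circuit.

\section{Negative moments of determinants}\label{sec3}

We say that a polynomial $f$ in the entries of a complex $N\times N$ matrix belongs to $\cP_m$ if $\lambda\mapsto f(X+\lambda Y)$ has degree at most $m$ for all $X$ and all $Y$ of rank one. For $Y$ of rank $k$ the degree is then at most $km$. The class $\cP_m$ is invariant under translations and unitary conjugations of the argument. Our example is $f(Y)=\det(B+cY\otimes I_m)$. In this section $C$ denotes absolute constants, and negative powers of zero are $+\infty$.

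\begin{Lemma}\label{dpp}
Let $\varphi_1,\dots,\varphi_n$ be orthonormal in $L^2(\nu)$, where $\nu$ is a measure on $\C$. Let $x=(x_1,\dots,x_n)$ have density $\frac1{n!}|\det(\varphi_k(x_i))|^2$ with respect to $\nu^{\otimes n}$, and put $d\mu=\frac1n\sum_k|\varphi_k|^2d\nu$. Suppose that $w\in\C^n$ and $K\ge1$ satisfy
\[
\sup_{\zeta\in\C}\int|y-\zeta|^{-1/2}d\mu(y)\le K,\qquad
\max_i\int|y-w_i|^{1/2}d\mu(y)\le K .
\]
If $g$ is a polynomial of degree at most $d$ in each variable and $0<s\le1/(4d)$, then
\[
\left\langle|g(x)|^{-s}\right\rangle\le(2eK)^n|g(w)|^{-s}.
\]
\end{Lemma}

\emph{Proof.} Let $h\ne0$ be a polynomial in one variable of degree at most $d$, with zeros $\zeta_k$. Then
\[
\left|\frac{h(w_i)}{h(y)}\right|\le\prod_k\left(1+\frac{|y-w_i|}{|y-\zeta_k|}\right).
\]
By the H\"older and Cauchy--Schwarz inequalities,
\begin{equation}\label{one}
\int\left|\frac{h(w_i)}{h(y)}\right|^sd\mu(y)\le
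\sup_\zeta\int\left(1+\frac{|y-w_i|}{|y-\zeta|}\right)^{1/4}d\mu(y)\le1+K\le2K .
\end{equation}
By Hadamard's inequality the law of $x$ is at most $(n^n/n!)\mu^{\otimes n}\le e^n\mu^{\otimes n}$. Now apply (\ref{one}) to each variable in turn. \hfill$\Box$

\medskip

We shall use the lemma for three classical ensembles.
\begin{itemize}
\item For the eigenvalues of a Haar unitary matrix, $\mu$ is uniform on the unit circle.
\item For the eigenvalues of a GUE matrix, $\mu$ has density at most $2$ and second moment $1$.
\item For the singular values of an $(N-2n)\times n$ matrix of independent centred complex Gaussian entries of variance $1/N$, with $n\le N/4$, the measure $\mu$ has density at most $3N/n$ and second moment at most $1$.
\end{itemize}
The two density bounds are checked in the Appendix. Note that $\int|y-\zeta|^{-1/2}d\mu\le1+4b$ if $\mu$ is a probability measure on the real line with density at most $b$.

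Given $n$, write $Y^\circ$ for the matrix obtained from $Y$ by replacing its last $n$ rows and last $n$ columns by zeros.

\begin{Prop}\label{neg}
Let $H$ be a GUE matrix of size $N$, let $f\in\cP_m$, and let $Z$ be a complex matrix with $\|Z\|\le R$, where $R\ge1$.

(a) If $0<s\le1/(8m)$, then $\left\langle|f(H)|^{-s}\right\rangle\le(CR)^N|f(Z)|^{-s}$.

(b) If $1\le n\le N/4$, $Z^\circ=0$ and $s=1/(16m)$, then
\[
\left\langle|f(H-H^\circ)|^{-s}\right\rangle\le(CRN/n)^{3n}|f(Z)|^{-s}.
\]
\end{Prop}

\emph{Proof.} Write $Z=Z_1+iZ_2$ with $Z_1,Z_2$ Hermitian. The polynomial $h(\lambda)=f(Z_1+\lambda Z_2)$ has degree at most $mN$ in case (a) and at most $2mn$ in case (b). Bernstein's inequality gives $|h(i)|\le(1+\sqrt2)^{\deg h}\max_{[-1,1]}|h|$. At the cost of doubling $R$ and of a factor $C^N$ or $C^n$ respectively, we may therefore assume that $Z$ is Hermitian.

(a) Write $H=V\diag(x)V^*$, where $V$ is Haar unitary and independent of $x$. For fixed $V$, the polynomial $f(H)$ has degree at most $m$ in each $x_i$. Apply Lemma \ref{dpp}, taking for $w$ the eigenvalues of $Z$. This gives
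\[
\left\langle|f(H)|^{-s}\right\rangle\le(CR)^N\left\langle|f(VZV^{-1})|^{-s}\right\rangle .
\]
Next write $V=O\diag(\zeta)O^*$, with $O$ unitary and independent of $\zeta$. As a function of a single $\zeta_i$, the matrix $VZV^{-1}$ has the form $Y_0+\zeta_iY_1+\zeta_i^{-1}Y_2$, where $Y_1$ and $Y_2$ have rank at most one. Hence $f(VZV^{-1})\prod_i\zeta_i^m$ is a polynomial of degree at most $2m$ in each $\zeta_i$. Lemma \ref{dpp} with $w=(1,\dots,1)$ completes the proof of (a).

(b) After a unitary change of the first $N-n$ coordinates, we may assume that all non-zero entries of $Z$ lie in the lower right $2n\times2n$ block. In blocks of sizes $N-2n$, $n$, $n$,
\[
H-H^\circ=\begin{pmatrix}0&0&G\\0&0&\kappa(H_1+iH_2)/\sqrt2\\
G^*&\kappa(H_1-iH_2)/\sqrt2&\kappa H_3\end{pmatrix},\qquad\kappa=\sqrt{n/N}.
\]
Here $G$ is Gaussian, $H_1,H_2,H_3$ are GUE matrices of size $n$, and all four are independent. The singular values of $G$ are independent of its singular vectors, and $f$ has degree at most $2m$ in each singular value. Lemma \ref{dpp} with $w=0$ lets us replace $G$ by zero, at the cost of a factor $(CN/n)^n$. As a function of any one $H_k$, the polynomial $f$ belongs to $\cP_{2m}$. By part (a) we can replace $H_1,H_2,H_3$ in turn by the matrices that produce $Z$. These have norm at most $CR/\kappa$, so each replacement costs a factor $(CR/\kappa)^n$. \hfill$\Box$

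\section{Lifting of small singular values}\label{sec4}

The statements in this section are deterministic. Constants depend only on $L$, and $p$ is assumed to be large in terms of $L$.

\medskip

\noindent{\bf Walk operators.}\hspace{1ex} Let $1\le b\le p$, and let $\cK_j$ be the space obtained from $\cH_p$ by replacing the factor at site $j$ by $\C^b$. Choose a walk $j_0,\dots,j_T$ in the graph, two isometries $u,v:\C^b\to\C^p$, and unitary maps
\[
\Gamma_i:\C^b\otimes\C^p\to\C^p\otimes\C^b,\qquad i=1,\dots,T .
\]
Let $u$ act at site $j_0$, let $v$ act at site $j_T$, and let $\Gamma_i$ act on the ordered pair of sites $(j_{i-1},j_i)$. Thus $\Gamma_i$ maps $\cK_{j_{i-1}}$ onto $\cK_{j_i}$. We call
\begin{equation}\label{walk}
E=v\,\Gamma_T\cdots\Gamma_1\,u^*:\ \cH_p\to\cH_p
\end{equation}
a \emph{walk operator} of width $b$ and length $T$. Clearly $\|E\|\le1$. Our first aim is to show that a narrow walk operator can connect any two small subspaces.

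\begin{Prop}\label{connect}
There is $c_1\in(0,1)$ with the following property. Let $\Pi,\Pi'$ be orthogonal projections in $\cH_p$ of the same rank $r=\rho p^L$, where $0<\rho\le e^{-2}$. Then there is a walk operator $E$ of width $b=\lceil p\rho^{1/(2L)}\rceil$ and length less than $10L^2$ such that $\Pi'E\Pi$ has at least $c_1r$ singular values $\ge c_1\rho$.
\end{Prop}

Put $\beta=b/p$. Since $p^{-L}\le\rho<1$, we have $\sqrt p\le b\le p$ and $\beta\ge\rho^{1/(2L)}\ge\rho$.

We need two elementary facts. First, let $Y\ge0$ be a random matrix of rank at most $r$, and suppose that for some $y,K>0$
\begin{equation}\label{count}
\langle\tr Y\rangle\ge yr,\qquad\langle\tr Y^2\rangle\le Ky^2r .
\end{equation}
Then some realization of $Y$ has at least $r/(4K)$ eigenvalues $\ge y/2$. Indeed, let $k$ be the number of such eigenvalues. They contribute at least $yr/2$ to the mean trace, so $yr/2\le\langle k\rangle^{1/2}\langle\tr Y^2\rangle^{1/2}$.

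Second, let $P$ be a uniformly random orthogonal projection of rank $b$ in $\C^p$, and let $F$ be the flip on $\C^p\otimes\C^p$. By unitary invariance,
\[
\langle P\otimes P\rangle=\frac{b(bp-1)}{p(p^2-1)}I+\frac{b(p-b)}{p(p^2-1)}F .
\]
The two coefficients are at most $\beta^2$ and $\beta/p$. Let $P$ act on the $j$th factor of a tensor product, and write $\tr_j$ for the partial trace over this factor. Then for every $Z\ge0$
\begin{equation}\label{haar}
\langle\tr ZP\rangle=\beta\tr Z,\qquad
\left\langle\tr\,(ZP)^2\right\rangle\le\beta^2\tr Z^2+\frac\beta p\tr\left[(\tr_jZ)^2\right].
\end{equation}

\begin{Lemma}\label{squeeze}
Let $\Pi$ and $b$ be as in Proposition \ref{connect}, and put $c_0=1/(128L^2)$. There are a site $j$ and an isometry $u:\C^b\to\C^p$ acting at $j$ such that $u^*\Pi u$ has at least $c_0r$ eigenvalues $\ge c_0\beta$.
\end{Lemma}

\emph{Proof.} Let $\omega=\Pi/r$ and $\ell=\ln(1/\rho)\ge2$. Write $S(J)$ for the von Neumann entropy of the restriction of the state $\omega$ to a set $J$ of sites. Strong subadditivity \cite{LR} states that $S(J\cup\{j\})-S(J)$ is a non-increasing function of the set $J\not\ni j$. Therefore, with $\Lambda=\{1,\dots,L\}$,
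\[
\sum_j\big[S(\Lambda)-S(\Lambda\setminus\{j\})\big]\le
\sum_j\big[S(\{1,\dots,j\})-S(\{1,\dots,j-1\})\big]=\ln r .
\]
So there is a site $j$ with $S(\Lambda)-S(\Lambda\setminus\{j\})\le\ln p-\ell/L$.

Let $\Theta=p^{-1}\tr_j\Pi$. Then $0\le\Theta\le I$ and $\tr_j\omega=p\Theta/r$. Let $\xi\ge0$ be a random variable whose law is the spectral measure of $-\ln\Theta$ in the state $\tr_j\omega$. We have $S(\Lambda)=\ln r$ and $S(\Lambda\setminus\{j\})=\langle\xi\rangle+\ln(r/p)$. Hence $\langle\xi\rangle\ge\ell/L$. On the other hand,
\[
\langle e^\xi\rangle=\frac pr\,\mathrm{rank}\,\Theta\le e^\ell .
\]
This gives $\langle(\xi-\ell)_+^2\rangle\le2$, and so $\langle\xi^2\rangle\le4\ell^2$. By the Paley--Zygmund inequality, the event $\xi\ge\ell/(2L)$ has probability $\kappa\ge1/(16L^2)$.

Let $Q$ be the spectral projection of $\Theta$ for the interval $[0,\rho^{1/(2L)}]$, extended by the identity at site $j$. The matrix $Z=Q\Pi Q$ has rank at most $r$ and satisfies
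\[
0\le Z\le I,\qquad\tr Z=\kappa r,\qquad\tr_jZ=p\Theta Q\le p\beta I .
\]
Take $u$ uniformly at random and put $Y=Z^{1/2}uu^*Z^{1/2}$. By (\ref{haar}), $\langle\tr Y\rangle=\beta\kappa r$ and $\langle\tr Y^2\rangle\le2\beta^2\kappa r$. This is (\ref{count}) with $y=\beta\kappa$ and $K=2/\kappa$. Thus for some $u$ the matrix $Y$ has at least $\kappa r/8$ eigenvalues $\ge\beta\kappa/2$. Its non-zero eigenvalues are those of $u^*Zu=Q(u^*\Pi u)Q$. The latter is a compression of $u^*\Pi u$, and the lemma follows. \hfill$\Box$

\begin{Lemma}\label{mix}
Let $\sqrt p\le b\le p$ and $d=bp^{L-1}$. Let $P$ and $P'$ be orthogonal projections of rank $k\ge1$ in $\cK_j$ and $\cK_{j'}$ respectively. There are a walk from $j$ to $j'$ of length $T<10L^2$ and unitaries $\Gamma_i$ along it such that $P'\Gamma_T\cdots\Gamma_1P$ has at least $k/48$ singular values $\ge\sqrt{k/(4d)}$.
\end{Lemma}

\emph{Proof.} Starting from $j$, go round a spanning tree $5L$ times, and then take a shortest path to $j'$. We count this path as part of the last round. The total length is at most $(10L+1)(L-1)<10L^2$. Choose the $\Gamma_i$ independently and uniformly at random.

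Label the factor $\C^b$ of $\cK_j$ by $0$ and the other factors by $1,\dots,L-1$. Each $\Gamma_i$ is a Haar unitary on two factors followed by their interchange. Thus, up to a fixed permutation of the factors which we absorb into $P'$, the product $\Gamma=\Gamma_T\cdots\Gamma_1$ is a product of independent Haar unitaries on pairs of factors $(0,l)$. A factor $l\ge1$ stays at its site until the walk enters that site. Hence every $l$ occurs in every round.

Consider operators on $\cK_j\otimes\cK_j$, with the Hilbert--Schmidt inner product. Averaging the conjugation by $U\otimes U$ over Haar unitaries $U$ on the pair $(0,l)$ defines an orthogonal projection $\cT_l$ in this space. Averaging over all unitaries of $\cK_j$ defines an orthogonal projection $\cT$, and $\cT\cT_l=\cT_l\cT=\cT$.

Our space is the tensor product, over $l=0,\dots,L-1$, of the spaces of operators on two copies of the factor $l$. In the $l$th space let $\mathcal I_l$ and $\mathcal F_l$ be the rank-one orthogonal projections onto the identity and onto the flip. The normalized identity and the normalized flip have inner product at most $1/b$, so $\|\mathcal I_l\mathcal F_l\|\le1/b$. The commutant of $\{U\otimes U\}$ is spanned by the identity and the flip. Therefore, in operator norm,
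\[
\cT_l=\mathcal I_0\mathcal I_l+\mathcal F_0\mathcal F_l+O(1/b),\qquad
\cT=\prod_{l=0}^{L-1}\mathcal I_l+\prod_{l=0}^{L-1}\mathcal F_l+O(1/b).
\]
Let $\mathcal R_i$ be the product of the $\cT_l$ over the $i$th round, and expand this product. Every term containing both $\mathcal I_0$ and $\mathcal F_0$ is $O(1/b)$. Since all $l$ occur, we get $\|\mathcal R_i-\cT\|\le C/b$. Also $\mathcal R_i\cT=\cT\mathcal R_i=\cT$. Hence, for large $p$,
\begin{equation}\label{design}
\|\mathcal R_{5L}\cdots\mathcal R_1-\cT\|=\|(\mathcal R_{5L}-\cT)\cdots(\mathcal R_1-\cT)\|\le(C/\sqrt p)^{5L}\le\frac1{2d^2}.
\end{equation}

Put $Y=P'\Gamma P\Gamma^*P'$. With $F$ the flip on $\cK_j\otimes\cK_j$,
\begin{align*}
\tr Y&=d^{-1}\tr\left[(P'\otimes I)\,\Gamma^{\otimes2}(P\otimes I)\,\Gamma^{*\otimes2}\right],\\
\tr Y^2&=\tr\left[F(P'\otimes P')\,\Gamma^{\otimes2}(P\otimes P)\,\Gamma^{*\otimes2}\right].
\end{align*}
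If $\Gamma$ were Haar distributed on $\cK_j$, then (\ref{haar}) with $(k,d)$ in place of $(b,p)$ would give $\langle\tr Y\rangle=k^2/d$ and $\langle\tr Y^2\rangle\le2k^3/d^2$. By (\ref{design}), the true averages differ from the Haar averages by at most $k/(2d^2)$ and $k^2/(2d^2)$ respectively. So (\ref{count}) holds with $r=k$, $y=k/(2d)$ and $K=12$. \hfill$\Box$

\medskip

\emph{Proof of Proposition \ref{connect}.} Let $k=\lceil c_0r\rceil$. Lemma \ref{squeeze} gives sites $j,j'$, isometries $u,v$ acting at these sites, and projections $P,P'$ of rank $k$ such that
\[
u^*\Pi u\ge c_0\beta P,\qquad v^*\Pi'v\ge c_0\beta P' .
\]
Take $\Gamma=\Gamma_T\cdots\Gamma_1$ from Lemma \ref{mix} and put $E=v\Gamma u^*$. Then
\[
\Pi'E\Pi E^*\Pi'\ge c_0\beta\,\Pi'v\Gamma P\Gamma^*v^*\Pi' .
\]
The right-hand side has the same non-zero eigenvalues as
\[
c_0\beta\,P\Gamma^*(v^*\Pi'v)\Gamma P\ge(c_0\beta)^2P\Gamma^*P'\Gamma P .
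\]
Since $d=\beta p^L$, at least $k/48$ squared singular values of $\Pi'E\Pi$ are at least $(c_0\beta)^2k/(4d)\ge c_0^3\beta\rho/4\ge c_0^3\rho^2/4$. \hfill$\Box$

\medskip

\noindent{\bf Iteration.}\hspace{1ex} Repeated use of Proposition \ref{connect} lifts all the small singular values, and the total width stays small.

\begin{Prop}\label{lift}
Let $0<\eta\le1$ and $0<\rho\le e^{-2}$. Let $M$ be a matrix on $\cH_p$ with at most $\rho p^L$ singular values less than $\eta$. Then there are finitely many walk operators $E_k$, of widths $b_k$ and lengths less than $10L^2$, and numbers $\varepsilon_k\ge0$, such that $\sum\varepsilon_k\le1$, $\sum b_k\le Cp\rho^{1/(2L)}$ and
\[
\ln\Big|\det\Big(M+\sum_k\varepsilon_kE_k\Big)\Big|\ge\ln{\det}_\eta M-C\sqrt\rho\,p^L .
\]
\end{Prop}

\emph{Proof.} We construct matrices $M_k$ and numbers $\eta_k$, starting from $M_0=M$ and $\eta_0=\eta$. Let $r_k=\rho_kp^L$ be the number of singular values of $M_k$ less than $\eta_k$. We stop when $r_k=0$.

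Suppose that $r_k>0$. In bases of singular vectors $M_k=\diag(\Sigma_1,\Sigma_2)$, where $\Sigma_1\ge\eta_kI$ and $\Sigma_2$ has size $r_k$. Put
\[
\gamma=c_1\rho_k,\qquad\varepsilon=\gamma\eta_k/8,\qquad h=\lceil c_1r_k/2\rceil .
\]
Proposition \ref{connect} gives a walk operator $E_k$ whose blocks $E^{ij}$ in these bases satisfy $\sigma_{2h-1}(E^{22})\ge\gamma$. By Weyl's inequality,
\[
\varepsilon\gamma\le\sigma_h(\Sigma_2+\varepsilon E^{22})+\sigma_h(\Sigma_2).
\]
So we can choose $\varepsilon_k\in\{0,\varepsilon\}$ with $\sigma_h(\Sigma_2+\varepsilon_kE^{22})\ge\varepsilon\gamma/2$. Put $M_{k+1}=M_k+\varepsilon_kE_k$.

The upper left block of $M_{k+1}$ has all its singular values $\ge\eta_k/2$. Its Schur complement differs from $\Sigma_2+\varepsilon_kE^{22}$ by at most $2\varepsilon^2/\eta_k=\varepsilon\gamma/4$ in norm. Hence the Schur complement has $h$ singular values $\ge\varepsilon\gamma/4=\gamma^2\eta_k/32$. The two unipotent matrices which reduce $M_{k+1}$ to block diagonal form have norm at most $1+2\varepsilon/\eta_k\le5/4$. It follows that $M_{k+1}$ has at least $p^L-r_k+h$ singular values not less than
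\[
\eta_{k+1}:=c_1^2\rho_k^2\,\eta_k/64 .
\]
Thus $\rho_{k+1}\le(1-c_1/2)\rho_k$, and the construction stops after some number $K$ of steps. The bound on $\sum b_k$ follows from $b_k\le2p\rho_k^{1/(2L)}$.

We have $\|M_K-M_k\|\le\sum_{i\ge k}\varepsilon_i\le\rho_k\eta_k/4$, and in particular $\sum\varepsilon_i\le1$. Consequently $\sigma_i(M_K)\ge(1-\rho_k/4)\sigma_i(M_k)\ge\eta_k/2$ for $i\le p^L-r_k$. Therefore
\[
\ln|\det M_K|\ge\sum_{i\le p^L-r_0}\ln\sigma_i(M)-\rho_0p^L-\sum_{k<K}(r_k-r_{k+1})\ln\frac2{\eta_{k+1}} .
\]
Summation by parts shows that the last sum equals
\[
r_0\ln\frac2\eta+\sum_{k<K}r_k\ln\frac{64}{c_1^2\rho_k^2}\ \le\ r_0\ln\frac1\eta+C\sqrt{\rho_0}\,p^L .
\]
In view of (\ref{deteta}), this is the required bound. \hfill$\Box$

\section{Proof of Theorem \ref{thm2}}\label{sec5}

We first show that sums of walk operators can be produced by two-site operators which vanish in the corner. Note that nothing is assumed about the entries of $B$ outside the corner.

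\begin{Prop}\label{clock}
Let $B$ be a matrix on $\cH_q$, and let $M$ be its compression to $\cH_p$. Let $E_k$ be walk operators of widths $b_k$ and lengths $T_k$, and let $\varepsilon_k\ge0$. Suppose that
\[
\sum_k(T_k+1)b_k\le q-p,\qquad\sum_k\varepsilon_k\le1 .
\]
Then there are matrices $Z_e$ on $\C^q\otimes\C^q$, with $\|Z_e\|\le7$ and with zero compression to $\C^p\otimes\C^p$, such that
\[
\Big|\det\Big(B+\sum_eZ_e\Big)\Big|\ge\Big|\det\Big(M+\sum_k\varepsilon_kE_k\Big)\Big| .
\]
Here $Z_e$ acts on the sites of $e$.
\end{Prop}

\emph{Proof.} Write $E_k=v_k\Gamma_{k,T_k}\cdots\Gamma_{k,1}u_k^*$ as in (\ref{walk}). In $\C^q\ominus\C^p$ choose mutually orthogonal copies $V_{k,i}$ of $\C^{b_k}$, for $0\le i\le T_k$. The index $i$ will serve as a clock. We regard the factors of $E_k$ as maps
\[
u_k^*:\C^p\to V_{k,0},\qquad
\Gamma_{k,i}:V_{k,i-1}\otimes\C^p\to\C^p\otimes V_{k,i},\qquad
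v_k:V_{k,T_k}\to\C^p .
\]
Extend them by zero to $\C^q$ or $\C^q\otimes\C^q$, and let them act on $\cH_q$ at the sites prescribed by the $k$th walk. Define
\[
\mathcal U=\sum_k\sqrt{\varepsilon_k}\,u_k^*,\qquad
\mathcal G=\sum_{k,i}\Gamma_{k,i},\qquad
\mathcal V=\sum_k\sqrt{\varepsilon_k}\,v_k .
\]
Let $\mathcal N$ be the sum, over all sites, of the projections onto $\C^q\ominus\C^p$. It counts the excited sites, and its kernel is $\cH_p$. For $\lambda\in\C$ put
\[
Z(\lambda)=\lambda(\mathcal U-\mathcal V)+\lambda^2(\mathcal N-\mathcal G).
\]

The operator $\mathcal U$ raises $\mathcal N$ by one, and $\mathcal V$ lowers it by one. The operator $\mathcal G$ commutes with $\mathcal N$ and vanishes on $\cH_p$. It is nilpotent, because it raises the sum of the clock indices of the excited sites. With respect to the decomposition $\cH_q=\cH_p\oplus\cH_p^\perp$,
\[
B+Z(\lambda)=\begin{pmatrix}M&-\lambda\mathcal V+O(1)\\
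\lambda\mathcal U+O(1)&\lambda^2(\mathcal N-\mathcal G)+O(\lambda)\end{pmatrix},\qquad\lambda\to\infty,
\]
where we keep the same letters for the relevant blocks. Hence $\det(B+Z(\lambda))$ is a polynomial of degree at most $2(q^L-p^L)$, and its coefficient in this degree is
\begin{equation}\label{top}
\det\left[(\mathcal N-\mathcal G)|_{\cH_p^\perp}\right]\,
\det\left[M+\mathcal V(\mathcal N-\mathcal G)^{-1}\mathcal U\right].
\end{equation}
The first factor equals $\det\mathcal N|_{\cH_p^\perp}\ge1$. The space $\mathcal U\cH_p$ lies in the eigenspace $\mathcal N=1$, on which $(\mathcal N-\mathcal G)^{-1}=\sum_{i\ge0}\mathcal G^i$. By the orthogonality of the $V_{k,i}$, we have on $\cH_p$
\[
\mathcal G^i\mathcal U=\sum_{k:\,T_k\ge i}\sqrt{\varepsilon_k}\,\Gamma_{k,i}\cdots\Gamma_{k,1}u_k^*,
\qquad
\mathcal V\mathcal G^i\mathcal U=\sum_{k:\,T_k=i}\varepsilon_kE_k .
\]
So the second factor in (\ref{top}) is $\det(M+\sum\varepsilon_kE_k)$. By Cauchy's estimate there is $\lambda$ with $|\lambda|=1$ for which $|\det(B+Z(\lambda))|$ is at least the modulus of (\ref{top}).

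It remains to distribute $Z(\lambda)$ over the edges. The parts of $\mathcal U$, $\mathcal V$ and $\mathcal N$ acting at a given site have norm at most $1$ each, since the $V_{k,i}$ are orthogonal and $\sum\varepsilon_k\le1$. Assign them to one edge containing that site. The $\Gamma_{k,i}$ acting on a given edge are partial isometries with orthogonal initial spaces and orthogonal ranges, so their sum has norm at most $1$. This gives $Z(\lambda)=\sum_eZ_e$ with $\|Z_e\|\le7$. Every term has zero compression to $\C^p\otimes\C^p$. \hfill$\Box$

\medskip

We can now prove Theorem \ref{thm2}. From here on constants may depend on $R$, the graph and the $c_e$. We take $\delta_0=1/8$.

The corner $W'$ has the law of $B'+t(p/q)X_p$, where $B'$ is the corner of $B$. We begin with a rough bound on its determinant. As a function of the GUE matrix on any one edge, $\det W'$ belongs to $\cP_m$ with $m=p^{L-2}$. Replace the GUE matrix on one edge $e$ by $(R+1)q\,(tpc_e)^{-1}I$, and the others by zero. Then $W'$ becomes $B'+(R+1)I$, whose determinant has modulus at least $1$. Proposition \ref{neg}(a), applied to each edge in turn, gives
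\[
\left\langle|\det W'|^{-1/(8m)}\right\rangle\le(2/t)^{Cp^2}.
\]
A GUE matrix of size $N$ has norm at most $3$ with probability at least $1-Ce^{-cN}$. Together with Markov's inequality, this shows that with probability at least $1-Ce^{-cp^2}$
\begin{equation}\label{rough}
\ln|\det W'|\ge-Cp^L\ln(2/t),\qquad\|W'\|\le C .
\end{equation}

Let $H_e^\circ$ be the compression of $H_e$ to $\C^p\otimes\C^p$, extended by zero. These matrices determine $W'$ and are independent of the matrices $H_e-H_e^\circ$. Fix values of the $H_e^\circ$ for which (\ref{rough}) holds, and put $\eta=(t/2)^{C_*\delta^{-2L}}$.

If $r$ singular values of $W'$ are less than $\eta$, then (\ref{rough}) gives $r\ln(1/\eta)\le Cp^L\ln(2/t)$. Hence $r\le\rho p^L$ with $\rho=(C/C_*)\delta^{2L}$. Choose the constant $C_*$ so large that $\rho\le\delta^2$ and that the walk operators which Proposition \ref{lift} provides for $M=W'$ satisfy
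\[
\sum_k(T_k+1)b_k\le10L^2\,Cp\rho^{1/(2L)}\le\delta q=q-p .
\]
Apply Proposition \ref{clock} to $\tilde B=B+t\sum_ec_eH_e^\circ$, whose corner is $W'$. We obtain matrices $Z_e$ with
\begin{equation}\label{good}
\ln\Big|\det\Big(\tilde B+\sum_eZ_e\Big)\Big|\ge\ln{\det}_\eta W'-C\delta q^L .
\end{equation}

Finally, $W=\tilde B+t\sum_ec_e(H_e-H_e^\circ)$. Apply Proposition \ref{neg}(b) to each edge in turn, with
\[
N=q^2,\qquad n=q^2-p^2\in[\delta N,2\delta N],\qquad m=q^{L-2},\qquad Z=Z_e/(tc_e).
\]
For $s=1/(16q^{L-2})$, the average over the matrices $H_e-H_e^\circ$ satisfies
\[
\left\langle|\det W|^{-s}\right\rangle\le(\delta t)^{-C\delta q^2}\,
\Big|\det\Big(\tilde B+\sum_eZ_e\Big)\Big|^{-s}.
\]
By Markov's inequality and (\ref{good}), the bound (\ref{main}) fails with conditional probability at most $e^{-\delta q^2}\le e^{-q}$. \hfill$\Box$

\section{Removal of the regularization}\label{sec6}

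We use two properties of the regularized determinant of a $D\times D$ matrix. First,
\[
\ln{\det}_\eta M=\max_{0\le k\le D}\left[\ln\|{\textstyle\bigwedge^k}M\|+(D-k)\ln\eta\right],
\]
so $\theta\mapsto\ln\det_\eta(M+\theta Y)$ is subharmonic on $\C$. Second, the Hoffman--Wielandt inequality for singular values gives
\begin{equation}\label{lip}
\frac1D\left|\ln{\det}_\eta(M+Y)-\ln{\det}_\eta M\right|\le\frac{\|Y\|_{HS}}{\eta\sqrt D}\le\frac{\|Y\|}\eta .
\end{equation}

We also recall the usual passage from potentials to measures. The logarithmic potentials of probability measures supported in a fixed disk are bounded in $L^2$ of any larger disk. If they converge in measure on the larger disk, they converge in $L^1$ there, and the measures converge weakly. By Fubini's theorem it is therefore enough to prove convergence of the potentials for almost every fixed $z$, almost surely or in probability as required.

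\medskip

\emph{Proof of Theorem \ref{thm1}.} Fix $z$, and for $\theta\in\C$ put
\[
\Phi_\eta(\theta)=\tau\left(\ln\max(|a+\theta x-z|,\eta)\right),\qquad
\Phi(\theta)=\tau\left(\ln|a+\theta x-z|\right).
\]
By (\ref{mom}), polynomial approximation and the Gaussian tail bound for $\|X_q\|$, the mean of $q^{-L}\ln\det_\eta(A_q+\theta X_q-zI)$ tends to $\Phi_\eta(\theta)$. By (\ref{lip}) the convergence is locally uniform in $\theta$, so $\Phi_\eta$ is subharmonic. As $\eta\downarrow0$, the functions $\Phi_\eta$ decrease to $\Phi$. Thus $\Phi$ is subharmonic or identically $-\infty$.

By (\ref{lip}) and the Gaussian Poincar\'e inequality, the variance of $q^{-L}\ln\det_\eta(A_q+\theta X_q-zI)$ is $O(|\theta|^2\eta^{-2}q^{-4})$. This is summable in $q$. Taking $\theta=1$ and letting $\eta\to0$, we find that almost surely
\begin{equation}\label{upper}
\limsup_{q\to\infty}q^{-L}\ln|\det(zI-W_q)|\le\Phi(1).
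\end{equation}
The proof of (\ref{rough}) applies equally with $p=q$. Hence the left-hand side of (\ref{upper}) is almost surely bounded below, and $\Phi(1)>-\infty$.

For the lower bound fix $\theta\in(1-\delta_0,1)$, and put $p=\lceil\theta q\rceil$. Apply Theorem \ref{thm2} with $t=1$ and $B=A_q-zI$. Since $\delta\to1-\theta$ and $\det_\eta$ is non-decreasing in $\eta$, we may use a fixed $\eta=\eta(\theta)>0$ for all large $q$. The corner $W'$ has the law of $A_p+(p/q)X_p-zI$. By the bounds on the mean and the variance, $p^{-L}\ln\det_\eta W'\to\Phi_\eta(\theta)\ge\Phi(\theta)$ almost surely. Theorem \ref{thm2} and the Borel--Cantelli lemma now give, almost surely,
\begin{equation}\label{lower}
\liminf_{q\to\infty}q^{-L}\ln|\det(zI-W_q)|\ge\theta^L\Phi(\theta)-C(1-\theta)\ln\frac1{1-\theta}.
\end{equation}

A connected plane set with more than one point is non-thin at every point of its closure \cite[Theorem 3.8.3]{Ra}. For the interval $(1-\delta_0,1)$ and the subharmonic function $\Phi$, this means that $\limsup_{\theta\uparrow1}\Phi(\theta)=\Phi(1)$. Let $\theta\uparrow1$ in (\ref{lower}) along a sequence on which this upper limit is attained. Together with (\ref{upper}), we obtain (\ref{pot}). The norms $\|W_q\|$ are almost surely bounded, so the convergence of $\mu_{W_q}$ follows. \hfill$\Box$

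\medskip

\emph{Proof of Theorem \ref{thm3}.} Put $\Psi(z)=\tau(\ln|a-z|)$, which is finite almost everywhere. It is enough to consider the disk $|z|\le\|A\|+2$, so we use Theorem \ref{thm2} with $R=2\|A\|+2$. Suppose that $t=t_q\to0$, and that $p=p_q<q$ is chosen so that $\delta=1-p/q\to0$ and $\delta\ln(1/(\delta t))\to0$. Let $\eta_q\to0$ be the corresponding value of $\eta$ in (\ref{main}). We claim that $\mu_{A_q+tX_q}\to\mu_a$ in probability, provided that
\begin{equation}\label{cond}
\liminf_{q\to\infty}p^{-L}\ln{\det}_{\eta_q}(A_p-zI)\ge\Psi(z)
\quad\text{for almost every $z$ in the disk.}
\end{equation}

Indeed, let $Y_q=p^{-L}\ln\det_{\eta_q}(A_p+t(p/q)X_p-zI)$. For Ginibre couplings the law of $X_p$ is invariant under multiplication by a phase. By subharmonicity,
\[
\langle Y_q\rangle\ge p^{-L}\ln{\det}_{\eta_q}(A_p-zI),
\]
so $\liminf\langle Y_q\rangle\ge\Psi(z)$. On the other hand, for fixed $\eta$ and large $q$, (\ref{lip}) gives
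\[
Y_q\le p^{-L}\ln{\det}_\eta(A_p-zI)+t\|X_p\|/\eta .
\]
Letting $q\to\infty$ and then $\eta\to0$, we get $\langle(Y_q-\Psi(z))_+\rangle\to0$. Hence $Y_q\to\Psi(z)$ in mean. By Theorem \ref{thm2}, for every $\varepsilon>0$ we have $q^{-L}\ln|\det(A_q+tX_q-zI)|\ge\Psi(z)-\varepsilon$ with probability tending to one. The matching upper bound follows from (\ref{lip}) in the same way as for $Y_q$. This proves the claim.

(i) Take $q-p=\lceil tq\rceil$. For each fixed $\eta$, the functions $p^{-L}\ln\det_\eta(A_p-zI)$ converge to a limit which is at least $\Psi(z)$. By (\ref{lip}) the convergence is uniform on the disk. Hence (\ref{cond}) holds if $\eta_q$ tends to zero slowly enough. This condition and the conditions on $\delta$ are all met when $t_q$ tends to zero slowly enough.

(ii) Take $q-p=\lceil q^{1-1/(4L)}\rceil$. Then $\delta\ln(1/(\delta t))\to0$ and
\[
\ln(1/\eta_q)\le Cq^{1/2}\ln(2/t)=o(q).
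\]
Let $\tilde A_p$ be the multilevel circulant on $\cH_p$ with symbol $f$. It differs from $A_p$ by a matrix of rank $O(p^{L-1})$ and bounded norm. In particular, $a$ is the operator of multiplication by $f$, and $\mu_a$ is the distribution of $f$. By the interlacing of singular values,
\[
p^{-L}\ln{\det}_{\eta_q}(A_p-zI)\ge p^{-L}\ln|\det(\tilde A_p-zI)|-\frac Cp\ln\frac C{\eta_q},
\]
and the last term tends to zero. The eigenvalues of $\tilde A_p$ are the values of $f$ on a uniform grid. Their counting measures converge to $\mu_a$, so their potentials converge to $\Psi$ in $L^1$ of the disk. Thus every subsequence has a further subsequence along which (\ref{cond}) holds. The claim applies along such subsequences, and this gives convergence in probability along the full sequence. \hfill$\Box$

\appendix
\section{Appendix}

Here we check the two density bounds used in Section \ref{sec3}. Let $\varphi_k$ be finitely many orthonormal eigenfunctions of $-d^2/dy^2+V(y)$, where $V\ge0$, with eigenvalues at most $2N$. We work on the line, or on the half-line with $\varphi_k(0)=0$. If $\varphi$ is a unit vector in their span, then $\|\varphi'\|_2^2\le2N$. Hence $|\varphi(y)|^2\le2\|\varphi\|_2\|\varphi'\|_2\le2\sqrt{2N}$. Maximizing over $\varphi$ at fixed $y$, we obtain
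\begin{equation}\label{kern}
\sum_k|\varphi_k(y)|^2\le2\sqrt{2N}.
\end{equation}

For the eigenvalues $x$ of a GUE matrix of size $N$, use the variable $y=x\sqrt{N/2}$. The $\varphi_k$ are the first $N$ Hermite functions, with $V=y^2$ and eigenvalues $2k+1\le2N$. By (\ref{kern}), the density of $\mu$ in the variable $x$ is at most $\sqrt{N/2}\cdot2\sqrt{2N}/N=2$.

For the singular values $x$ of the $(N-2n)\times n$ Gaussian matrix, use $y=x\sqrt N$ and put $\alpha=N-3n\ge1$. The $\varphi_k$ are the normalized Laguerre functions $y^{\alpha+1/2}e^{-y^2/2}L_k^\alpha(y^2)$, $0\le k<n$. They correspond to $V=y^2+(\alpha^2-1/4)/y^2$, with eigenvalues $4k+2\alpha+2\le2N$. By (\ref{kern}), the density of $\mu$ in the variable $x$ is at most $\sqrt N\cdot2\sqrt{2N}/n\le3N/n$.

\begin{thebibliography}{99}

\bibitem{BPZ} Basak, A., Paquette, E., Zeitouni, O.: Regularization of non-normal matrices by Gaussian noise -- the banded Toeplitz and twisted Toeplitz cases. Forum Math. Sigma {\bf 7}, e3 (2019).

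\bibitem{Br} Brown, L.G.: Lidskii's theorem in the type II case. In: Geometric Methods in Operator Algebras (Kyoto, 1983). Pitman Res. Notes Math. {\bf 123}, 1--35 (1986).

\bibitem{CC} Charlesworth, I., Collins, B.: Matrix models for $\varepsilon$-free independence. Arch. Math. {\bf 116}, 585--600 (2021).

\bibitem{CGH2} Chen, C.-F., Garza-Vargas, J., van Handel, R.: A new approach to strong convergence II. The classical ensembles. E-preprint arXiv:2412.00593.

\bibitem{CKMYZ} Collins, B., Kitagawa, Y., Miyagawa, A., Yuan, W., Zhong, P.: Brown measures and spectral convergence for arbitrary GUE polynomials. E-preprint arXiv:2611.12785.

\bibitem{CY} Collins, B., Yuan, W.: Strong convergence for tensor GUE random matrices. E-preprint arXiv:2407.09065.

\bibitem{CGH} Cook, N., Guionnet, A., Husson, J.: Spectrum and pseudospectrum for quadratic polynomials in Ginibre matrices. Ann. Inst. H. Poincar\'e Probab. Stat. {\bf 58}, 2284--2320 (2022).

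\bibitem{Fe} Feynman, R.P.: Quantum mechanical computers. Found. Phys. {\bf 16}, 507--531 (1986).

\bibitem{FK} Fyodorov, Y.V., Khoruzhenko, B.A.: On absolute moments of characteristic polynomials of a certain class of complex random matrices. Commun. Math. Phys. {\bf 273}, 561--599 (2007).

\bibitem{GKZ} Guionnet, A., Krishnapur, M., Zeitouni, O.: The single ring theorem. Ann. Math. {\bf 174}, 1189--1217 (2011).

\bibitem{GWZ} Guionnet, A., Wood, P.M., Zeitouni, O.: Convergence of the spectral measure of non-normal matrices. Proc. Amer. Math. Soc. {\bf 142}, 667--679 (2014).

\bibitem{HL} Haagerup, U., Larsen, F.: Brown's spectral distribution measure for $R$-diagonal elements in finite von Neumann algebras. J. Funct. Anal. {\bf 176}, 331--367 (2000).

\bibitem{Han} Han, Y.: Brown measure convergence for the spectrum of polynomials in Ginibre matrices. E-preprint arXiv:2606.01664.

\bibitem{HS} Han, Y., Song, Z.: A new second-moment method for spectral measures of inhomogeneous non-Hermitian random matrices. E-preprint arXiv:2611.25547.

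\bibitem{HaL} Harrow, A.W., Low, R.A.: Random quantum circuits are approximate 2-designs. Commun. Math. Phys. {\bf 291}, 257--302 (2009).

\bibitem{HM} Harrow, A.W., Mehraban, S.: Approximate unitary $t$-designs by short random quantum circuits using nearest-neighbor and long-range gates. Commun. Math. Phys. {\bf 401}, 1531--1626 (2023).

\bibitem{KKR} Kempe, J., Kitaev, A., Regev, O.: The complexity of the local Hamiltonian problem. SIAM J. Comput. {\bf 35}, 1070--1097 (2006).

\bibitem{LR} Lieb, E.H., Ruskai, M.B.: Proof of the strong subadditivity of quantum-mechanical entropy. J. Math. Phys. {\bf 14}, 1938--1941 (1973).

\bibitem{LW} Loomis, L.H., Whitney, H.: An inequality related to the isoperimetric inequality. Bull. Amer. Math. Soc. {\bf 55}, 961--962 (1949).

\bibitem{ML} Morampudi, S.C., Laumann, C.R.: Many-body systems with random spatially local interactions. Phys. Rev. B {\bf 100}, 245152 (2019).

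\bibitem{Ra} Ransford, T.: Potential Theory in the Complex Plane. Cambridge University Press: Cambridge, 1995.

\bibitem{RV} Rudelson, M., Vershynin, R.: Invertibility of random matrices: unitary and orthogonal perturbations. J. Amer. Math. Soc. {\bf 27}, 293--338 (2014).

\bibitem{SSZ} Shah, R., Srivastava, N., Zeng, E.: Sparse pseudospectral shattering. E-preprint arXiv:2411.19926.

\bibitem{Sj} Sj\"ostrand, J.: Eigenvalue distribution for non-self-adjoint operators with small multiplicative random perturbations. Ann. Fac. Sci. Toulouse Math. {\bf 18}, 739--795 (2009).

\bibitem{Sn} \'Sniady, P.: Random regularization of Brown spectral measure. J. Funct. Anal. {\bf 193}, 291--313 (2002).

\bibitem{TV} Tao, T., Vu, V.: Random matrices: universality of ESDs and the circular law (with an appendix by M. Krishnapur). Ann. Probab. {\bf 38}, 2023--2065 (2010).

\end{thebibliography}
\end{document}
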